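\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Multiplicity and stability of singularities]
{Multiplicity and stability of singularities of the two-convex level set flow}
\author{Claude}
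\date{Autonomous unpublished manuscript}

\begin{abstract}
An isolated singular point of a two-convex level set flow has a finite
multiplicity and an index. We show that a small perturbation of the initial
hypersurface cannot increase the total multiplicity near the point and
preserves the total index. No hypothesis on the perturbed flow is needed.
At the first singular time the bound is attained at every isolated singular
point, and every singular curve can be broken into arbitrarily many points.
Hence a singular component at that time is stable exactly when it is a point
of multiplicity one. The method also shows that the singular set of any
mean-convex flow in $\R^n$ consists of finitely many closed analytic
$(n-2)$-manifolds and a compact set of dimension at most $n-3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma_0\subset\R^n$, $n\ge3$, be a smooth closed connected embedded
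hypersurface which is \textbf{mean-convex}, that is, has positive mean
curvature. Its \textbf{level set flow} (LSF) is given by $\Sigma_t=\{u=t\}$,
where the \textbf{arrival time function} $u$ vanishes on $\Sigma_0$ and solves
\[
M[u]:=-\Delta u+\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2}=1
\]
in the viscosity sense on the enclosed region \cite{ES}. The \textbf{singular
set} $\cS=\{\nabla u=0\}$ is compact. For each $p\in\cS$ there are
$k\in\{0,\dots,n-2\}$ and orthonormal coordinates
$x=(y,z)\in\R^{d+1}\times\R^k$ centered at $p$, with $d=n-1-k$, such that
\begin{equation}\label{taylor}
u(x)=u(p)+U(x)+o(|x|^2),\qquad U(x):=-\frac{|y|^2}{2d}
\end{equation}
(see \cite{W2,HK,CM1,CM3}). The point is \textbf{round} if $k=0$. Otherwise it
is \textbf{$k$-cylindrical}, with \textbf{axis} $\{y=0\}$. If $\Sigma_0$ is
$(k+1)$-convex, meaning that its $k+1$ smallest principal curvatures have
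positive sum, then no axis has dimension greater than $k$ \cite{CHN,HK}.

Guo \cite{G} studied two-convex flows with finitely many singular times. He
showed that $\cS$ has finitely many components, each a point or a $C^1$ curve,
and sorted them into three types. Closed curves and local maxima of $u$ are of
\textbf{vanishing type}. An isolated cylindrical point $p$ is of
\textbf{splitting type} if $\{u>u(p)\}$ approaches it from both ends of the
axis, and of \textbf{bumpy type} if it does so from one end only. His main
theorem \cite[Theorem 1.3]{G} says that near each component a perturbed flow
has exactly one singular component, of the same type, provided that
\begin{enumerate}
\item[(H1)] the perturbed flow has at most one singular time near each
component;
\item[(H2)] the normal of the original flow satisfies an angle condition near
each splitting component;
\item[(H3)] the perturbed flow does become singular near each bumpy component.
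\end{enumerate}
Fang, Han and Wang \cite{FHW} have since proved that the singular set of a
two-convex flow always consists of finitely many points and closed real
analytic curves; they report a closely related independent result of Sun, Wang
and Xue. Our aim is to describe the perturbed flow without (H1)--(H3).

At a $k$-cylindrical point $p$, fix a small $r_0>0$ and consider, as in
\cite{CM4,FHW}, the \textbf{profile}
\[
T(z)=\max_{|y|\le r_0}u(y,z).
\]
The \textbf{order} and the \textbf{multiplicity} of $p$ are
\[
m(p)=\lim_{R\to0}\frac{\log\sup_{|z|\le R}|T(z)-T(0)|}{\log R},
\qquad \mu(p)=m(p)-1,
\]
where $m(p)=\infty$ if $T$ is constant near $0$. Round points are given
multiplicity $1$. Our first result concerns all mean-convex flows.

\begin{thm}\label{structure}
Let $\Sigma_0$ be mean-convex and let $k\ge1$. Every $k$-cylindrical point has
an order in $\{2,3,\dots\}\cup\{\infty\}$. Those of infinite order form a
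$k$-dimensional real analytic submanifold which is relatively open in $\cS$.
Those of finite order form a set of Hausdorff dimension at most $k-1$.

If $\Sigma_0$ is $(k+1)$-convex, as is always the case for $k=n-2$, then $\cS$
is the disjoint union of finitely many closed real analytic $k$-manifolds and
a compact set of Hausdorff dimension at most $k-1$.
\end{thm}

For $k=1$ this is due to \cite{FHW}, whose analysis also gives directional
gradient inequalities for larger $k$. What is new here is the dimension bound,
and the resulting decomposition, for $k\ge2$. Earlier, White \cite{W1} proved
$\dim\cS\le n-2$. Up to a set of lower dimension, the $k$-cylindrical points
were known to be \emph{contained} in $k$-dimensional submanifolds that are
Lipschitz \cite{CM2}, and indeed $C^{2,\alpha}$ \cite{SWX}. Theorem
\ref{structure} is proved in Section \ref{sec:strata}.

Now let $\Sigma_0$ be two-convex. Define the \textbf{index} $\iota(p)$ of an
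isolated singular point to be $1$, $-1$ or $0$ according as $p$ is of
vanishing, splitting or bumpy type. The following is our main result.

\begin{thm}\label{stability}
Let $\Sigma_0$ be two-convex, let $\Sigma_0^i\to\Sigma_0$ in $C^4$, and let
$\cS^i$ be the singular set of the LSF of $\Sigma_0^i$. Let $\cC$ be a
component of $\cS$ and $\cO$ a sufficiently small neighborhood of $\cC$. The
following hold for all large $i$.
\begin{enumerate}
\item If $\cC=\{p\}$, then $\cS^i\cap\cO$ is finite and
\[
\sum_{q\in\cS^i\cap\cO}\mu(q)\le\mu(p)<\infty,\qquad
\sum_{q\in\cS^i\cap\cO}\iota(q)=\iota(p).
\]
When these points are ordered along the axis of $p$, consecutive points occur
at different times, and the vanishing and splitting types alternate.
\item If $\cC$ is a closed curve, then $\cS^i\cap\cO$ is either one closed real
analytic curve or a finite set with at least two singular times.
\end{enumerate}
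\end{thm}

The proof is in Section \ref{sec:types}. In Section \ref{sec:unfold} we show
that the bound is sharp in a strong sense.

\begin{thm}\label{sharp}
Let $\Sigma_0$ be two-convex and let $\cC$ be a singular component at the first
singular time. There are $\Sigma_0^i\to\Sigma_0$ in $C^\infty$ such that
$\cS^i\cap\cO$ has exactly $\mu(p)$ points if $\cC=\{p\}$, and is finite with
cardinality tending to infinity if $\cC$ is a curve.
\end{thm}

Call $\cC$ \textbf{stable} if, whenever $\Sigma^i_0\to\Sigma_0$ in $C^4$, the
set $\cS^i\cap\cO$ is eventually a single component of the same type as $\cC$.

\begin{cor}\label{corollary}
\cite[Theorem 1.3]{G} holds without {\rm(H2)}. Points of multiplicity one are
stable, and at the first singular time they are the only stable components.
\end{cor}

Persistence of neckpinches that disconnect the hypersurface was proved by
Schulze and Sesum \cite{SS}, and stability of nondegenerate ones by Sun and Xue
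\cite{SX}; see also \cite{CDS}. Generic flows are treated in \cite{Sz,DHS}.
Theorem \ref{stability} counts the singular points of every nearby flow at a
singularity of any order, such as the degenerate neckpinches of \cite{AV}. It
takes the place of the Sturmian zero count that is available under rotational
symmetry \cite{AAG}.

Two questions are left open. We do not prove that a general mean-convex flow
has finitely many singular times. Also, at a later singular time Theorem
\ref{sharp} applies only after restarting the flow beyond the preceding
singular time, so the perturbation is made there and not on $\Sigma_0$.

The main tool is Proposition \ref{key}, which approximates the profile of any
nearly cylindrical region by a holomorphic function, uniformly over all flows.
Support functions of sections and holomorphic axial translations are also used
in \cite{FHW}. The latter device is Angenent's parameter trick \cite{An}, which
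we localize as in \cite{EPS}. Our holomorphic function is the correction of the
speed that makes all sections vanish at the same time. The proofs do not rely
on \cite{FHW}.

\section{Mean-convex LSF near a cylinder}

This section contains the real estimates. Section \ref{sec:blow} recalls known
facts about blow-ups. In Section \ref{sec:lin} we linearize the equation
uniformly up to the axis, and in Section \ref{sec:flat} we deduce that a neck
persists as long as its profile is nearly constant.

\subsection{Necks and blow-ups}\label{sec:blow}

Let $u^i$ be the arrival time functions of $\Sigma^i_0\to\Sigma_0$; the constant
sequence is allowed. Besides \eqref{taylor} we use the following facts.
\begin{enumerate}
\item[(F1)] Near $\cS$, the gradients of $u$ and $u^i$ are Lipschitz with a
common constant $K$. These functions are smooth off their critical sets.
Moreover $u^i\to u$ in $C^1_{loc}$, and the flows converge smoothly off $\cS$
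(\cite{HK,CM3}, \cite[Section 2]{G}).
\item[(F2)] If $x_i\to p\in\cS$, $R_i\to0$ and $|\nabla u^i(x_i)|=O(R_i)$, a
subsequence of $R_i^{-2}(u^i(x_i+R_i\,\cdot)-u^i(x_i))$ converges in
$C^1_{loc}(\R^n)$. We call the limit $v$ the \textbf{blow-up} at $(x_i,R_i)$.
Its superlevel sets are convex and its critical points are global maxima
\cite{W2,HK}. If $\Sigma_0$ is two-convex and $v$ has a critical point, then
either these sets are compact or $v$ is the arrival time function of a round
cylinder with one-dimensional axis \cite{BC}.
\item[(F3)] Rescale a flow parabolically about a spacetime point. If the
rescaled flow is sufficiently close to shrinking $k$-cylinders at two times,
then at all intermediate times it is as close as we wish to a single such
cylinder. This is independent of the length of the interval
(\cite{CM1,CM5}; see \cite{BL} for this form).
\end{enumerate}

A \textbf{solution} will mean an arrival time function as in (F1), up to rigid
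motion, parabolic scaling and addition of a constant. Constants depend only on
$n$ and $K$ unless stated otherwise. We write $B_R\subset\R^k$ and
$\BB_R\subset\mathbb C^k$ for closed balls, and
\[
S=S^d,\qquad r=r(t)=\sqrt{-2dt},\qquad \alpha=1/n.
\]
On $S\times\R^k$, the symbols $\nabla$ and $D$ denote derivatives in
$\omega\in S$ and in $z$. The projection onto spherical harmonics of degree $l$
is $\Pi_l$.

\begin{defn}
For an affine map $\ell:\R^k\to\R^{d+1}$ put
$U_\ell=-\dist(\cdot,\operatorname{graph}\ell)^2/(2d)$. The box
\[
N=\{|z-z_0|\le R,\ |y-\ell(z)|\le nR\}
\]
is a \textbf{neck} of a solution $u$, of radius $R$ over $z_0$, at time $t_0$
and with \textbf{error} $e$, if $|u-t_0-U_\ell|\le eR^2$ on $N$. It is an
\textbf{$\varepsilon$-neck} if $e\le\varepsilon$ and $|D\ell|\le\varepsilon$.
Its profile $T(z)$ is the maximum of $u$ on the section of $N$ over $z$. We
write $N_0=\{|z|\le1,\ |y|\le n\}$.
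\end{defn}

Let $\varepsilon$ be small and $t_0=0$. Then $|T|\le eR^2$, and the maxima are
attained within $C\sqrt e\,R$ of the graph of $\ell$. So the profile does not
change when we pass to a smaller neck of comparable radius. By (F1), $\nabla u$
is close to $\nabla U_\ell$. Hence interior estimates \cite{EH} and Schauder
theory apply for $|z-z_0|\le 3R/4$ and $t/R^2$ in a fixed compact subset of
$(-2,0)$. There the sections $\{y:u(y,z)\ge t\}$ are strictly convex, and their
support function $h(\omega,z,t)$ satisfies
\begin{equation}\label{reg}
|\nabla^aD^b\partial_t^c(h-h_\ell)|\le C_{abc}\,e\,R^{1-b-2c},\qquad
h_\ell:=\ell(z)\cdot\omega+r\sqrt{1+|D\ell^{\mathsf T}\omega|^2}.
\end{equation}

In the next lemma $p=0$ is a $k$-cylindrical point, the coordinates are those
of \eqref{taylor}, and $T^i(z)=\max_{|y|\le r_0}u^i(y,z)$. We take
$x_i=(y_i,z_i)\to0$ and $R_i\to0$.

\begin{lem}\label{blow}
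{\rm(a)} If the blow-up at $(x_i,\rho_i)$ is a rotation of $U$ and
$R_i\ge\rho_i$, then the blow-up at $(x_i,R_i)$ is $U$. If the $x_i$ are
$k$-cylindrical points of $u^i$, it is $U$ for every choice of $R_i$.

{\rm(b)} Let $\Sigma_0$ be two-convex, and let the blow-up $v$ at $(x_i,R_i)$
satisfy $\nabla v(0)=0$ and $v\ne U$. Then $v<0$ off the origin, and for each
$L>0$ and large $i$, $u^i$ has exactly one critical point within $LR_i$ of
$x_i$.

{\rm(c)} Assume the situation of {\rm(a)}, or that $\Sigma_0$ is two-convex and
$x_i\in\cS^i$. Then for $|z-z_i|\le R_i$ the maximum $T^i(z)$ is attained only
within $O(R_i)$ of $x_i$. In the second case $T^i(z_i)$ is attained only at
$x_i$, for large $i$.
\end{lem}

\begin{proof}
(a) At scales tending to zero sufficiently slowly the blow-up is $U$, by
\eqref{taylor} and (F1). At suitable scales $o(\rho_i)$ it is still a rotation
of $U$. Apply (F3) between the two. For $k$-cylindrical $x_i$, the scale
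$\rho_i$ can be taken arbitrarily small.

(b) By (F2) and (a), the negative level sets of $v$ are smooth, closed and
convex. They are strictly convex by the strong maximum principle, and so are
the nearby components of the rescaled level sets of $u^i$. All of these shrink
to round points \cite{H}.

(c) Otherwise there are maximum points at a distance $R_i'$ from $x_i$, with
$R_i'>0$ and $|z-z_i|=o(R_i')$. We have $R_i'\to0$, because $0$ is the only
maximum point of $u$ on its section. The blow-up $v$ at $(x_i,R_i')$ then has
$v(y,0)\ge0$ for some $|y|=1$. This contradicts (a) or (b).
\end{proof}

By (c), $T^i$ is the profile of the necks centered at $x_i$ that appear below.

\subsection{Comparison and linearization}\label{sec:lin}

The first lemma limits the influence of the ends of a tube on its middle. It is
proved by doubling variables.

\begin{lem}\label{compare}
Let $\Lambda\ge1$, $s>0$, $0\le\beta\le\frac12$, and let
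$\cK\subset\{|z-z_0|\le\Lambda\sqrt s\}$ be compact. Let $v_1,v_2$ be
$K\sqrt s$-Lipschitz on $\cK$, bounded by $Ks$, and $C^1$ in the interior.
Assume that in the interior each $v=v_1,v_2$ satisfies:
\begin{enumerate}
\item[(i)] near noncritical points $v$ is smooth, $|\nabla^2v|\le K$ and
$|M[v]-1|\le\beta$;
\item[(ii)] if $x_0$ is critical, then $v(x)\ge v(x_0)-K|x-x_0|^2$ near $x_0$,
and $v<v(x_0)$ somewhere in every open ball in $\cK$ whose closure contains
$x_0$.
\end{enumerate}
Suppose $|v_1-v_2|\le E$ on $\cK$ and $|v_1-v_2|\le E_0$ on
$\partial\cK\cap\{|z-z_0|<\Lambda\sqrt s\}$. Then
\[
|v_1-v_2|\le E_0+C\beta s+CE/\Lambda\qquad\text{on }\cK\cap\{z=z_0\}.
\]
\end{lem}

Solutions satisfy (i) with $\beta=0$, and they satisfy (ii) by \eqref{taylor}.

\begin{proof}
We may assume $0<E\le2Ks$. Put
\[
\chi=\frac{E|z-z_0|^2}{\Lambda^2s},\qquad
\varrho=\frac{C_1E}{\Lambda\sqrt s},\qquad a=\frac{1+\beta}{1-\beta},
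\]
and maximize $v_1(x)-av_2(x')-\chi(x)$ over $x,x'\in\cK$ with
$|x-x'|\le\varrho$. If $x$ or $x'$ lies on $\partial\cK$, the maximum is at most
$E_0+C\beta s+C\varrho\sqrt s$. By symmetry in $v_1,v_2$, it suffices to rule
out the other case when $C_1$ is large.

Suppose both points are interior. By (ii), $x'$ is not critical for $v_2$. Hence
$x-x'=\varrho\mathbf n$ with $|\mathbf n|=1$, and
\[
\nabla(v_1-\chi)(x)=a\nabla v_2(x')=\sigma\mathbf n,\qquad
0<\sigma\le 3K\sqrt s .
\]
If $x$ is critical for $v_1$, replace $v_1$ by the paraboloid in (ii). For unit
$\xi\perp\mathbf n$ and $\tau>0$, the second order condition in the direction
$(\xi,(1+\tau)\xi)$ reads
\[
\nabla^2(v_1-\chi)(x)(\xi,\xi)\le
a(1+\tau)^2\nabla^2v_2(x')(\xi,\xi)+\sigma\tau^2/\varrho .
\]
Take the trace over $\mathbf n^\perp$ and choose $\tau=\varrho/((n-1)\sigma)$.
This gives
\[
-\tr_{\mathbf n^\perp}\nabla^2(v_1-\chi)(x)\ge1+\beta+\frac{\varrho}{(n-1)\sigma}.
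\]
The left side is at most $1+\beta+C|\nabla\chi|/\sigma+C|\nabla^2\chi|$. Indeed,
either the direction of $\nabla v_1(x)$ is within $2|\nabla\chi|/\sigma$ of
$\mathbf n$, or $\nabla v_1(x)=0$ and $\sigma=|\nabla\chi|$. Therefore
$\varrho\le CE/(\Lambda\sqrt s)$, which is false for $C_1>C$.
\end{proof}

In the variables $y=r(t)\omega$, the linearization of $M$ at $U$ is the equation
\begin{equation}\label{linear}
w_t=\Delta_zw+r^{-2}\Delta_Sw .
\end{equation}
Put $a_l=l(l+d-1)/d$. By a \textbf{homogeneous solution} of degree $a_l+j$ we
mean a product $r^{a_l}Y(\omega)H(z,t)$, where $Y$ is a spherical harmonic of
degree $l$ and $H$ is a caloric polynomial, parabolically homogeneous of degree
$j$.

\begin{lem}\label{expand}
Let $w$ solve \eqref{linear} in the interior of $N_0$ off the axis, with
$|w|\le1$. Then $w$ extends continuously to the axis. For every $\gamma>0$, on
$\frac12N_0$ it is a sum of homogeneous solutions of degree less than $\gamma$
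and a remainder $O(|x|^\gamma)$. All bounds depend only on $n$ and $\gamma$.
\end{lem}

\begin{proof}
As functions of $(z,t)$, $r^{-a_l}\Pi_lw$ is caloric and
$r^{-2a_l}\|\sum_{j\ge l}\Pi_jw\|_{L^2(S)}^2$ is subcaloric. Both are bounded by
a power of $1/|t|$. At interior points the heat Poisson kernel of a ball is
$O(e^{-c/(t-t')})$, and $t-t'\le|t'|$. So both functions are bounded up to $t=0$
on smaller balls, and the first is smooth up to $t=0$. Expand the first in a
Taylor series when $a_l<\gamma$. For the remaining modes use the second,
together with interior estimates at scale $r$.
\end{proof}

\begin{lem}\label{linearize}
Let solutions $v_i,v_i'$ converge uniformly to $U$ on $N_0$, with
$|v_i'-v_i|\le\varepsilon_i\to0$. A subsequence of $(v_i'-v_i)/\varepsilon_i$
converges locally uniformly in the interior of $N_0$, axis included, to a
solution $w$ of \eqref{linear}.
\end{lem}

\begin{proof}
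Off the axis both flows converge smoothly to the cylinder. The difference of
their support functions solves a linear parabolic equation with convergent
coefficients, so Schauder estimates give the limit $w$ there. It is continuous
by Lemma \ref{expand}. Fix a small $s$ and apply Lemma \ref{compare} to
$v_i'-\varepsilon_iw(0,z_0)$ and $v_i$ on
$\{|y|\le\sqrt s,\ |z-z_0|\le s^{1/4}\}$, with $E=2\varepsilon_i$. On the section
over $z_0$ we find that $\limsup_i|(v_i'-v_i)/\varepsilon_i-w(0,z_0)|$ is at
most $Cs^{1/4}$ plus the oscillation of $w$ on this set. The bound is locally
uniform in $z_0$. Let $s\to0$.
\end{proof}

\subsection{Improvement of flatness}\label{sec:flat}

The next lemma is in the spirit of the neck improvement theorem of \cite{BC}.

\begin{lem}\label{improve}
There are $\theta\in(0,\frac14]$, $\eta>0$ and $C$ with the following property.
Let an $\eta$-neck of radius $R$ over $z_0$ at time $0$ have axis $\ell$ and
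error $e$, and let $|T|\le\eta eR^2$. Then it contains a neck of radius
$\theta R$ over $z_0$ at time $0$ with error $\theta^\alpha e$, whose axis
$\ell'$ satisfies $|\ell'-\ell|\le CeR$ on $B_R(z_0)$.
\end{lem}

\begin{proof}
Fix $\theta$ and $C$, to be chosen, and suppose that solutions $v_i$ with errors
$e_i$ are counterexamples for $\eta_i\to0$. Scale and move them so that $R=1$,
$z_0=0$ and $\ell=0$. By Lemma \ref{linearize}, $w_i=(v_i-U)/e_i\to w$. On the
axis $w_i\le\eta_i$. At the maximum points of the original sections
$w_i\ge-\eta_i$, and these points accumulate at every point of the axis. Thus
$w=0$ on the axis, so the caloric function $\Pi_0w$ vanishes to infinite order
at $t=0$. Since $a_1=1$ and $a_2=2+2/d$, Lemma \ref{expand} gives
\[
w=y\cdot\ell_*(z)+O(|x|^{2+2\alpha}),
\]
where $\ell_*$ is affine and universally bounded. Also
$U_{de_i\ell_*}=U+e_i\,y\cdot\ell_*(z)+O(e_i^2)$. For universal $\theta$ and $C$,
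the axes $de_i\ell_*$ now give a contradiction.
\end{proof}

\begin{cor}\label{iterate}
Consider an $\varepsilon$-neck of radius $1$ over $0$ at time $0$, with
$\varepsilon$ small and $|T|\le\delta$. For $|z_0|\le\frac12$ and
$\sqrt{\delta/\varepsilon}\le R\le\frac12$, $R>0$, it contains a neck of radius
$R$ over $z_0$ at time $0$ with error $C(\varepsilon R^\alpha+\delta R^{-2})$.
The new axis is within $C\varepsilon$ of the old one on $B_1$.
\end{cor}

\begin{proof}
Iterate Lemma \ref{improve} with radii $\theta^j/2$ and errors
$4\max\{\varepsilon\theta^{j\alpha},\delta\theta^{-2j}/\eta\}$. In the given
range these errors have sum at most $C\varepsilon$.
\end{proof}

\begin{rem}\label{tilt}
The order of a cylindrical point $q$ may be computed in any orthonormal
coordinates centered at $q$ in which its axis has small slope. Indeed, let
$T,T'$ be the profiles in two such systems, let $R$ be small, and let
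$|T-u(q)|\le\delta$ on $B_R$, where $0<\delta\ll R^2$. Then $T'\le u(q)+\delta$
on $B_{R/4}$. By Corollary \ref{iterate} and \eqref{reg}, the centers of the
sections of $\{u\ge u(q)-C\delta\}$ form a continuous graph over $B_{R/2}$ close
to the axis. By Brouwer's theorem it meets every section of the second system
over $B_{R/4}$. So $T'\ge u(q)-C\delta$ there.
\end{rem}

\section{Analytic approximation of the profile}

The goal of this section is the following proposition. Section \ref{sec:speed}
sets up a flow with corrected speed, and Section \ref{sec:keyproof} compares it
with the LSF.

\begin{prop}\label{key}
There are $\varepsilon_0,\delta_0,\kappa,b\in(0,\frac12)$ with the following
property. Consider an $\varepsilon_0$-neck of radius $1$ over $0$ at time $0$
with $|T|\le\delta$, where $0<\delta\le\delta_0$. There is a real polynomial $g$
with $|g|\le1$ on $\BB_\kappa$ and
\begin{equation}\label{keyeq}
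\sup_{B_\rho}|T-g|\le\delta^{3b}\sup_{B_\rho}|T|+\exp(-\delta^{-b})
\qquad\text{for }\delta^b\le\rho\le\kappa .
\end{equation}
If $T\equiv0$, then over $B_\kappa$ the singular set in the neck equals
$\{u=0\}$ and is a real analytic graph.
\end{prop}

We use two consequences of the two constants theorem, applied on complex lines.
Let $g$ be holomorphic on $\BB_1$, possibly with values in a Banach space. If
$|g|\le1$ on $\BB_1$ and $|g|\le X\le1$ on $B_\rho$, where $\rho\le1$, then
\begin{align}
|g|&\le X^{c/\log(2/\rho)}&&\text{on }B_{1/2},\label{two1}\\
|g|&\le X^{1-C\tau}&&\text{on }\BB_\tau,\text{ if }\rho=1\text{ and }
\tau\le\tfrac12.\label{two2}
\end{align}

\subsection{Flow with corrected speed}\label{sec:speed}

Let $\fB h=\nabla^2h+h\,g_S$, viewed as a $(d+1)\times(d+1)$ matrix that
annihilates $\omega$. Note that $\fB\Pi_1=0$ and $\tr\fB=\Delta_S+d$. In terms
of the support function of the sections, mean curvature flow reads
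$h_t=\Phi[h]$, where
\[
\Phi[h]=\Big(\delta_{ab}-\frac{h_ah_b}{1+|Dh|^2}\Big)
\big(h_{ab}-(\fB h)^{-1}(\nabla h_a,\nabla h_b)\big)-\tr(\fB h)^{-1}.
\]
Here subscripts are $z$-derivatives and the inverse is taken on $\omega^\perp$.
To verify this, insert $\max_\omega(y\cdot\omega-h)$ into the level set
equation. On its zero set this function has gradient $(\omega,-Dh)$, and its
Hessian in the direction $(\xi,\zeta)$ is
\[
-D^2h(\zeta,\zeta)+(\fB h)^{-1}
(\xi^\top-\zeta^a\nabla h_a,\ \xi^\top-\zeta^a\nabla h_a).
\]

Write $h=r+w$ and
\[
Jw=(w,\nabla w,Dw,\nabla Dw,rD^2w,\fB w/r),\qquad
L=\Delta_z+r^{-2}(\Delta_S+d).
\]
The flow with speed $(1+f(z))H$, that is $h_t=(1+f)\Phi[h]$, becomes
\begin{equation}\label{forced}
r(\partial_t-L)w+df=Q(Jw,f),
\end{equation}
where $Q$ is a convergent power series without constant or linear terms.

Let $\mathcal E$ be the Besov space $B^{d+2}_{2,\infty}(S)\subset C^1(S)$, and
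let
\[
\cX=L^\infty\big((-1,0);C^{\alpha/2}(\R^k;\mathcal E)\big),
\]
with norm $\|\cdot\|$. Both are Banach algebras. Let $P_j$, $j\ge0$, be the
inhomogeneous Littlewood--Paley operators in $z$. Split the spherical harmonics
into the block $l=0$ and the blocks $2^i\le l<2^{i+1}$. Then $\|F\|$ is
equivalent to the supremum, over all $j$ and all blocks $\Pi$, of
\[
(1+l)^{d+2}\,2^{j\alpha/2}\sup_{z,t}\|\Pi P_jF\|_{L^2(S)},
\]
where $l$ is the lowest degree in the block.

\begin{lem}\label{solve}
Let $0<s\le\frac14$, and let $F\in\cX$ vanish for $t<-4s$. There is a unique
pair $w(\omega,z,t)$, $f(z)$ with $Jw,f\in\cX$ and
\[
r(\partial_t-L)w+df\,1_{\{t>-s\}}=F,\qquad w=0\ \text{ for }t\le-4s .
\]
It satisfies $\|Jw\|+\|f\|\le C\|F\|$, with $C$ independent of $s$. For $t\le-s$,
$w$ depends only on $F|_{\{t<-s\}}$.
\end{lem}

\begin{proof}
We estimate each piece $\Pi P_j$ separately, in the norm
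$|\cdot|=\sup_z\|\cdot\|_{L^2(S)}$. Normalize so that the piece of $F$ has
$|F|\le1$ at all times. On this piece $e^{\sigma\Delta_z}$ has norm at most
$Ce^{-c4^j\sigma}$ for $0\le\sigma\le1$. Put $r'=r(t')$. In degree $l\ge1$,
\[
w(t)=\int_{-4s}^t\Big(\frac r{r'}\Big)^{a_l-1}
e^{(t-t')\Delta_z}F(t')\,\frac{dt'}{r'} .
\]
If $l\ge2$, then $a_l-2\ge cl^2$. Since $(\log r)_t=-d/r^2$, we get
$(l^2+4^jr^2)|w|\le Cr$, which controls every entry of $Jw$.

If $l=1$, use $r'\ge\max\{r,\sqrt{t-t'}\}$ to get $(2^j+4^jr)|w|\le C$. This
suffices because $\fB w=0$.

If $l=0$, then $a=rw$ solves $a_t-\Delta_za=F-df1_{\{t>-s\}}$. Boundedness of
$\fB w/r$ forces $a(\cdot,0)=0$, which means
\[
df=\mathfrak m(D)\int_{-4s}^0e^{|t'|\Delta_z}F(t')\,dt',\qquad
\mathfrak m(\xi)=|\xi|^2+\frac{|\xi|^2}{e^{s|\xi|^2}-1}.
\]
The last term is $s^{-1}$ times a Schwartz function of $\sqrt s\,\xi$. Hence
$|f|\le C(4^j+s^{-1})\min\{s,4^{-j}\}\le C$. Duhamel's formula now gives
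$4^j|a|\le C$, and then $|a_t|\le C$. So $|a|\le Cr^2$ and
$(1+4^jr^2)|w|\le Cr$. The formulas also prove uniqueness and the last
assertion.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{sec:keyproof}

Translate in $y$ so that the axis of the neck passes through the origin.

\smallskip\noindent\emph{Step 1: the LSF as an approximate solution.}
Put $t_1=-\delta^{2/3}$ and $r_1=r(t_1)$, and let $\delta_0\ll\varepsilon_0^6$.
By Corollary \ref{iterate} and \eqref{reg}, the support function $h=r+w$ of the
LSF is defined for $|z|\le\frac12$ and $-1\le t\le t_1$. Near each point it is
within $C\varepsilon_0r^{1+\alpha}$ of some $h_\ell$ with
$|\ell(0)|+|D\ell|\le C\varepsilon_0$, with the corresponding derivative
bounds. Therefore $Y=(Jw,rw_t)$ satisfies
\[
|Y|_{\mathcal E}\le C\varepsilon_0,\qquad
|DY|_{\mathcal E}\le C\varepsilon_0r^{\alpha-1},\qquad
|Y_t|_{\mathcal E}\le C\varepsilon_0r^{\alpha-2}.
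\]
Going back, if necessary, to a time where $r\approx|z-z'|$, we obtain
$|Y(z,t)-Y(z',t)|_{\mathcal E}\le C\varepsilon_0|z-z'|^\alpha$.

For $t>t_1$ redefine
\[
w(t)=\Pi_1w(t_1)+\frac r{r_1}(1-\Pi_1)w(t_1).
\]
Then $Y(t)$ is a bounded linear image of $Jw(t_1)$, so the $C^\alpha$ bound in
$z$ persists. This extension reproduces the exact solutions $h_\ell-r$. Hence
for $t>t_1$ the function $w$ solves \eqref{forced} with $f=0$, up to an error of
size $Cr_1^\alpha$ in $\mathcal E$.

Multiply $w$ by a cutoff function that equals $1$ on
$\{|z|\le\frac13,\ t\ge-\frac23\}$ and is supported in
$\{|z|<\frac12,\ t>-1\}$. Call the product $\bar w$, and write
\[
r(\partial_t-L)\bar w-Q(J\bar w,0)=F_0+F_1 .
\]
Here $F_1$ is the left side multiplied by $1_{\{t>t_1\}}$ and by a cutoff
function that equals $1$ on $B_{1/4}$ and is supported in $B_{1/3}$.
Interpolating between $C^0$ and $C^\alpha$ for $F_1$, we get
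\begin{equation}\label{sources}
\begin{gathered}
\|J\bar w\|+\|F_0\|\le C\varepsilon_0,\qquad\|F_1\|\le C\delta^{\alpha/6},\\
F_0=0\quad\text{on }\{|z|\le\tfrac14,\ t\ge-\tfrac23\}.
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 2: complex translations.}
Fix a smooth $\varphi(z,t)$ supported in $\{|z|<\frac14,\ t>-\frac23\}$. For
$t\ge-\frac14$ let it be independent of $t$, with $\varphi(0,t)=1$. For small
$\lambda\in\R^k$ let $\Psi_\lambda$ be the change of variables
$z\mapsto z+\lambda\varphi(z,t)$. It leaves $F_0$ unchanged. Consider, for
$s\le\frac14$, the problem
\begin{equation}\label{problem}
r(\partial_t-L)w+df1_{\{t>-s\}}=Q_\lambda(Jw,f1_{\{t>-s\}})+F_0,\qquad w(-1)=0.
\end{equation}
Here $Q_0=Q$, and $Q_\lambda$ is defined by the chain rule so that composition
with $\Psi_\lambda$ takes solutions for $0$ to solutions for $\lambda$. The new
coefficients are smooth in $(z,r)$ and rational in $\lambda$. So $Q_\lambda$
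extends holomorphically to small $\lambda\in\mathbb C^k$ as a map near the
origin of $\cX$. It fixes the origin, and its Lipschitz constant on a ball of
radius $\varrho$ is at most $C(|\lambda|+\varrho)$.

Take $s=\frac14$. Lemma \ref{solve} and the contraction principle give a
solution $(w^\lambda,f^\lambda)$ of \eqref{problem} of size $C\varepsilon_0$. It
is unique in a fixed small ball and holomorphic in $\lambda$ on a fixed complex
ball. For real $\lambda$, uniqueness gives
\begin{equation}\label{equiv}
(w^\lambda,f^\lambda)=(w^0,f^0)\circ\Psi_\lambda .
\end{equation}
The pair $(\bar w,0)$ solves the problem for $\lambda=0$ with source $F_0+F_1$.
So $\|f^\lambda\|\le C\|F_1\|$ for real $\lambda$. By \eqref{sources} and
\eqref{two2}, there is a fixed small $\kappa$ with
\[
\|f^\lambda\|\le\delta^{\alpha/12}\qquad\text{for }\lambda\in\BB_{4\kappa}.
\]

If $T\equiv0$, we may take $t_1=0$. Then $F_1=0$ and $w^0=\bar w$. The flow is
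regular for $t<0$, and its sections shrink to points $\Gamma(z)$. The center of
the section over $z=\lambda$ is given by $\Pi_1w^\lambda(\cdot,0,t)$, which is
bounded and holomorphic in $\lambda$. Letting $t\to0$ shows that $\Gamma$ is
analytic. This proves the last assertion of the proposition.

\smallskip\noindent\emph{Step 3: postponing the correction.}
Given a small solution $(w,f)$ of \eqref{problem} for $s$, seek one for $s/4$ of
the form $(w+w',f')$, with $w'=0$ for $t\le-s$. The equation is
\begin{multline*}
r(\partial_t-L)w'+df'1_{\{t>-s/4\}}\\
=df1_{\{t>-s\}}+Q_\lambda(Jw+Jw',f'1_{\{t>-s/4\}})-Q_\lambda(Jw,f1_{\{t>-s\}}).
\end{multline*}
Lemma \ref{solve} and the contraction principle solve it with
$\|Jw'\|+\|f'\|\le C_2\|f\|$, where $C_2\ge4$ is fixed. Holomorphy in $\lambda$
and \eqref{equiv} are preserved. Repeat this step $j$ times, where $j$ is
maximal with $C_2^j\le\delta^{-\alpha/24}$. The total change is at most
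$C\delta^{\alpha/24}$, so all solutions stay small. We arrive at a solution of
\eqref{problem} with
\[
\tfrac14\delta^{\alpha/24}\le s\le\delta^{c}.
\]
Denote it by $(w,f)$ when $\lambda=0$. By \eqref{equiv},
$\lambda\mapsto f^\lambda(0)$ is a holomorphic extension of $f$ to
$\BB_{4\kappa}$, bounded by $\delta^{\alpha/24}$.

For $t\le-s<t_1$, the functions $w$ and $\bar w$ solve the same equation with
the same initial value. Applying Lemma \ref{solve} to their difference on the
successive intervals $(-4^{-i},-4^{-i-1})$ shows that $w=\bar w$ for $t\le-s$.

\smallskip\noindent\emph{Step 4: comparison with the LSF.}
For $|z|\le3\kappa$ and $-s\le t<0$, the function $h=r+w$ defines a flow with
speed $(1+f)H$ that starts from $\{u=-s\}$. Its sections are nearly round of
radius $r$, and $rh_t=-d+O(\varepsilon_0)$. So they shrink monotonically to the
points of a Lipschitz graph $y=\Gamma(z)$. The initial value satisfies
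\eqref{reg} and $f$ is analytic. Parabolic regularity therefore gives
scale-invariant bounds on all derivatives for $|z|\le2\kappa$. There the arrival
time function $v$ of this flow satisfies
\[
M[v]=\frac1{1+f},\qquad |\nabla^2v|\le C,\qquad
-v\approx|\nabla v|^2\approx|y-\Gamma(z)|^2
\]
off the graph.

Fix $z_0\in B_\kappa$ and put $f_0=f(z_0)$. The functions $u-sf_0$ and
$(1+f_0)v$ agree on $\{u=-s\}$. Let $E(\varrho)$ be the maximum of their
absolute difference on the part of $\{u\ge-s\}$ in the neck over
$B_\varrho(z_0)$. Lemma \ref{compare}, with a large fixed $\Lambda$, gives
\[
E(\varrho)\le Cs\osc_{B_{s^{1/4}}(z_0)}f+\tfrac12E(\varrho+\Lambda\sqrt s)
\qquad\text{if }\varrho+\Lambda\sqrt s\le s^{1/4}.
\]
Iterate, use $E\le Cs$, and maximize over the section at $z_0$. We obtain
\begin{equation}\label{local}
|T(z_0)-sf(z_0)|\le Cs\osc_{B_{s^{1/4}}(z_0)}f+Ce^{-cs^{-1/4}}.
\end{equation}

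Let $g$ be the Taylor polynomial of $sf$ of degree
$N=\lfloor s^{-1/20}\rfloor$. Then $|g-sf|\le2^{-N}$ and $|g|\le1$ on
$\BB_{2\kappa}$. Let $s^{1/20}\le\rho\le\kappa$ and $\rho'=\rho+s^{1/4}$.
Markov's inequality gives
\[
s^{1/4}\sup_{B_{\rho'}}|Dg|\le\frac{s^{1/4}N^2}{\rho}\sup_{B_{\rho'}}|g|
\le s^{1/10}\sup_{B_{\rho'}}|g| .
\]
In particular $\sup_{B_{\rho'}}|g|\le2\sup_{B_\rho}|g|$. So \eqref{local} yields
\[
\sup_{B_\rho}|T-g|\le Cs^{1/10}\sup_{B_\rho}|g|+C2^{-N}.
\]
Using $|g|\le|T|+|T-g|$ and $s\le\delta^c$, we get \eqref{keyeq} for small $b$
and $\delta_0$. \qed

\section{Singular set of mean-convex LSF}

In this section we prove Theorem \ref{structure}. Section \ref{sec:degree}
attaches to the profile a degree that cannot increase as the scale shrinks.
Section \ref{sec:uc} shows that a nonconstant profile has a degree, and Section
\ref{sec:strata} completes the proof.

\subsection{Degree of the profile}\label{sec:degree}

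For a polynomial or power series $g$, let $g_j$ be its homogeneous part of
degree $j$ and put $|g_j|=\sup_{\BB_1}|g_j|$. We choose constants in this order:
$\nu$ small, $C_*$ large, $\varepsilon_1$ small.

\begin{defn}\label{degree}
Put $T_{z_0,R}=R^{-2}(T(z_0+R\,\cdot)-T(z_0))$. The profile $T$ has
\textbf{degree} $m\ge1$ and \textbf{amplitude} $A>0$ at $(z_0,R)$ if there is a
real polynomial $g$ with
\[
A=|g_m|=\max_{j\ge1}|g_j|\le e^{-C_*m},\qquad
|T_{z_0,R}-g|\le A^{1+b}\ \text{ on }B_{1/2}.
\]
It does so \textbf{strongly} if the last bound holds with $A^{1+2b}$.
\end{defn}

In this situation $|g_0|\le A^{1+b}$, and $|g-g_0|\le A$ on $\BB_{1/2}$. By
\eqref{two2} and Cauchy's estimate on $\BB_\nu$, we have
$\sup_{B_{1/2}}|g-g_0|\ge\nu^{2m}A$. Hence
\begin{equation}\label{amp}
\tfrac12\nu^{2m}A\le\sup_{B_{1/2}}|T_{z_0,R}|\le3A .
\end{equation}

\begin{lem}\label{monotone}
Let $T$ be the profile of an $\varepsilon_1$-neck of radius $R$ over $z_0$, with
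degree $m$, amplitude $A$ and polynomial $g$ at $(z_0,R)$. Then $T$ strongly has
a degree $m'\le m$ at $(z_0,\nu R)$, with a polynomial $g'$ such that
\begin{equation}\label{recursion}
|g_j'-\nu^{j-2}g_j|\le A^{1+b/2}\qquad\text{for all }j .
\end{equation}
\end{lem}

\begin{proof}
Normalize so that $z_0=0$, $R=1$ and $T(0)=0$. Apply Proposition \ref{key} at
radius $\frac12$ with $\delta=12A$. It gives $\tilde g$, bounded by $1$ on
$\BB_{\kappa/2}$, with $|T-\tilde g|\le CA^{1+3b}$ on $B_{\kappa/2}$. Thus
$|g-\tilde g|\le2A^{1+b}$ on $B_{\kappa/2}$. By \eqref{two2},
$|g-\tilde g|\le2A^{1+3b/4}$ on $\BB_\nu$ if $\nu$ is small. Put
$g'=\nu^{-2}\tilde g(\nu\,\cdot)$. Cauchy's estimate gives \eqref{recursion}.

For large $C_*$ we have $A^{b/2}\le\nu^m/4$. So $A'=\max_{j\ge1}|g_j'|$ is
attained at some $m'\le m$, and
\[
\tfrac12\nu^{m-2}A\le A'\le2\nu^{m'-2}A .
\]
The approximation error $C\nu^{-2}A^{1+3b}$ is then at most $(A')^{1+2b}$. It
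remains to check that $A'\le e^{-C_*m'}$. If $m'<m$, use $2/\nu\le e^{C_*}$. If
$m'=m\ge3$, use $A'\le A$. If $m'=m\le2$, then \eqref{amp} gives
$A'\le C\nu^{-5}\varepsilon_1\le e^{-2C_*}$.
\end{proof}

\begin{cor}\label{order}
Let $q=(y_0,z_0)$ be a $k$-cylindrical point such that the boxes centered at $q$
of all radii up to $R$ are $\varepsilon_1$-necks. If $T$ has degree $m_0$ at
$(z_0,R)$, then $q$ has an integer order $m$ with $2\le m\le m_0$. For large $j$,
$T$ strongly has degree $m$ at $(z_0,\nu^jR)$. The amplitudes $A_j$ tend to $0$,
and all limits of the normalized polynomials $g^{(j)}/A_j$ are nonzero and
homogeneous of degree $m$. If $m\ge3$, then
\begin{equation}\label{leading}
T(z_0+z)=T(z_0)+G(z)+o(|z|^m)
\end{equation}
for a homogeneous polynomial $G\ne0$ of degree $m$.
\end{cor}

\begin{proof}
Iterate Lemma \ref{monotone}. The degree becomes a constant $m$, and $A_j\to0$
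by \eqref{taylor} and \eqref{amp}. By \eqref{recursion},
$A_{j+1}/A_j\to\nu^{m-2}$. So $m\ge2$, and $m$ is the order by \eqref{amp} and
Remark \ref{tilt}. For $l\ne m$, the bounded sequence $x_j=|g_l^{(j)}|/A_j$
satisfies $x_{j+1}=\nu^{l-m}x_j+o(1)$, so it tends to $0$. If $m\ge3$, then
$\sum A_j^{b/2}<\infty$. Hence $\nu^{-j(m-2)}g_m^{(j)}$ has a nonzero limit,
which gives \eqref{leading}.
\end{proof}

\begin{rem}\label{recenter}
The gap between the two exponents in Definition \ref{degree} allows us to move
the center.

(a) Let $p=0$ be as in Corollary \ref{order}, of order $m$, and let $z_i\to0$.
For each large fixed $j$, the polynomial $g^{(j)}$ also serves for $T^i$ at
$(z_i,\nu^jR)$ once $i$ is large. So $T^i$ has degree $m$ at $(z_i,R_i)$, where
$R_i\to0$ as slowly as we wish.

(b) Let $T^i$ strongly have bounded degree at $(z_i,R_i)$, with amplitudes
$A_i\to0$ and polynomials $g^i$. Suppose $g^i/A_i\to G$ inside $\BB_1$ and
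$(z_i'-z_i)/R_i\to\zeta$, where $|\zeta|<\frac12$. Let $m'$ be the vanishing
order of $G-G(\zeta)$ at $\zeta$. Then for each small fixed $\lambda>0$ and large
$i$, $T^i$ has degree $m'$ at $(z_i',\lambda R_i)$. To see this, expand $g^i$
about the new center; the new amplitudes are comparable to $A_i$.
\end{rem}

\subsection{Unique continuation}\label{sec:uc}

\begin{prop}\label{uc}
Let $0$ be a $k$-cylindrical point. Either $T$ is constant near $0$, or it has a
degree at $(0,R)$ for arbitrarily small $R$.
\end{prop}

\begin{proof}
Let $T(0)=0$ and assume that $T$ is not constant near $0$. Then
$\delta(R)=R^{-2}\sup_{B_R}|T|$ is positive and tends to $0$. Fix a small
$\tau>0$.

\smallskip\noindent\emph{Case 1: $\delta(\tau R)\ge\delta(R)^{1+\tau}$ for
arbitrarily small $R$.} Rescale such an $R$ to $1$, put $\delta=\delta(R)$, and
take $g$ from Proposition \ref{key}. Then $|T-g|\le2\delta^{1+3b}$ on
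$B_\kappa$, and $|g|\le2\delta^{1-C\tau}$ on $\BB_{4\tau}$ by \eqref{two2}. So
$g'=(2\tau)^{-2}g(2\tau\,\cdot)$ satisfies
\[
|g_j'|\le\tau^{-2}2^{-j}\delta^{1-C\tau},\qquad
A:=\max_{j\ge1}|g_j'|\ge\tfrac18\delta^{1+\tau}.
\]
The maximum is attained at an $m$ with $2^m\le8\tau^{-2}\delta^{-(C+1)\tau}$.
If $\tau$ and then $\delta$ are small, it follows that
$A\le\delta^{1/2}\le e^{-C_*m}$ and $\tau^{-2}\delta^{1+3b}\le A^{1+b}$. Thus $T$
has degree $m$ at $(0,2\tau R)$.

\smallskip\noindent\emph{Case 2: $\delta(\tau R)<\delta(R)^{1+\tau}$ for all
small $R$.} Iterating, we find $a\in(0,1)$ with
\begin{equation}\label{flat}
|T(z)|\le\exp(-|z|^{-a})
\end{equation}
near $0$. After rescaling, \eqref{flat} holds on $B_1$ and $N_0$ is an
$\varepsilon$-neck, with $\varepsilon$ as small as we wish. For a large $N$ put
\[
s_j=\tfrac14\theta^j,\qquad \varrho_0=\tfrac12,\qquad
\varrho_{j+1}=\varrho_j-s_j,\qquad\delta_j=\varepsilon\theta^{Nj}.
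\]
We prove by induction that $|T|\le\delta_j$ on $B_{\varrho_j}$. Since
$\varrho_j\ge\frac16$, this gives $T=0$ on $B_{1/6}$, a contradiction.

The claim holds for $j=0$. Assume it up to $j$. If $z\in B_{\varrho_j}$ and
$i<j$, then $B_{s_i}(z)\subset B_{\varrho_i}$. So Lemma \ref{improve} gives
$C\varepsilon$-necks over $z$ at time $0$, of all radii in $[s_j,\frac14]$. For
$z\in B_{\varrho_{j+1}}$ let
\[
R=R(z)=\min\{\tfrac14,\varrho_j-|z|\}\ge s_j .
\]
Proposition \ref{key} applies on $B_R(z)$ with $\delta=\delta_j^{1/2}$. Using
\eqref{keyeq}, then \eqref{two1}, then \eqref{keyeq} again, we obtain
\begin{equation}\label{three}
\sup_{B_{\rho R}(z)}|T|\le R^2e^{-X}\ \Longrightarrow\
\sup_{B_{\kappa R/2}(z)}|T|\le8R^2e^{-cX/\log(2/\rho)}
\end{equation}
whenever $0\le X\le\delta^{-b}$ and $\delta^b\le\rho\le\kappa$.

By \eqref{flat}, we may first use \eqref{three} at $z=0$ with $\rho=\delta^b$ and
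$X=\delta^{-ab}$. Then move outwards along a radius in steps of length
$\kappa R(z)/4$, using \eqref{three} with $\rho=\kappa/4$. Any point of
$B_{\varrho_{j+1}}$ is reached in at most $C(j+1)$ steps. Hence
\[
-\log\sup_{B_{\varrho_{j+1}}}|T|\ge C^{-j-1}\delta_j^{-ab/4}-C,
\]
with $C$ independent of $N$ and $\varepsilon$. Choose $N$ with
$\theta^{-Nab/8}\ge C$, and then $\varepsilon$ small. The right side then exceeds
$-\log\delta_{j+1}$ for every $j$. This closes the induction.
\end{proof}

\subsection{Structure of the strata}\label{sec:strata}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $p$ be $k$-cylindrical. By Proposition \ref{uc} and Corollary \ref{order},
its order exists and is infinite exactly when $T$ is locally constant. In that
case Proposition \ref{key} shows that near $p$ the set $\cS$ is an analytic
$k$-dimensional graph of local maxima of $u$. Its points are $k$-cylindrical by
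Corollary \ref{iterate}, and they have infinite order.

Let $Z_m$ be the set of $k$-cylindrical points of order $m<\infty$, and let
$p=0\in Z_m$. Take a subsequence of the scales $R_j=\nu^jR$ in Corollary
\ref{order} along which $g^{(j)}/A_j\to G$. Suppose that $q_j\in Z_m$ and that
$q_j/R_j$ converges to a point of norm less than $\frac12$. This point is
critical for $U$, so it has the form $(0,\zeta)$. By Remark \ref{recenter}(b),
Lemma \ref{blow}(a) and Corollary \ref{order} at $q_j$, the polynomial
$G-G(\zeta)$ vanishes to order at least $m$ at $\zeta$. Since $G$ is homogeneous
of degree $m\ge2$, this forces $\zeta\cdot DG\equiv0$. Such $\zeta$ form a proper
subspace of $\R^k$.

Thus for every $\varepsilon>0$ and all small $R$, the part of $Z_m$ within
distance $R$ of $p$ lies within $\varepsilon R$ of a $(k-1)$-plane. A set with
this property at each of its points has Hausdorff dimension at most $k-1$
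\cite[Section 3.4]{Si}.

Finally let $\Sigma_0$ be $(k+1)$-convex. The $k$-cylindrical points have the
largest possible Gaussian density, so they form a closed set. On this set the
order is upper semicontinuous, by Remark \ref{recenter}(a), Lemma \ref{blow}(a)
and Corollary \ref{order}. So the $k$-cylindrical points of infinite order form
a compact manifold without boundary, which is open and closed in $\cS$. The rest
of $\cS$ has dimension at most $k-1$, by what we have proved for each axis
dimension and because round points are isolated.
\end{proof}

\section{Stability of singular components}

From now on $\Sigma_0$ is two-convex, hence so is $\Sigma^i_0$ for large $i$. We
let $p=0$ be a cylindrical point, so that $z\in\R$. Section \ref{sec:mult}
bounds the total multiplicity near $p$. Section \ref{sec:types} reads off the
types from the profile, and Section \ref{sec:unfold} constructs the
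perturbations of Theorem \ref{sharp}.

\subsection{Multiplicity}\label{sec:mult}

\begin{lem}\label{notone}
Let $q_i=(y_i,z_i)\in\cS^i$ tend to $0$, and let the blow-up at $(q_i,R_i)$ be
$U$. Then for large $i$, $T^i$ does not have degree $1$ at $(z_i,R_i)$.
\end{lem}

\begin{proof}
Otherwise iterate Lemma \ref{monotone} as long as the boxes centered at $q_i$
are $\varepsilon_1$-necks. The degree stays $1$, and the amplitude at least
doubles at each step. So we reach a radius $R_i'$ at which $T^i$ has degree $1$
but the box is not an $\varepsilon_1$-neck. The blow-up at $(q_i,R_i')$ is not
$U$. By Lemma \ref{blow}(b),(c), $T^i_{z_i,R_i'}$ is negative at both points
$\pm\frac14$ for large $i$. But by Definition \ref{degree}, its value at one of
them is at least $A(\frac14-\frac1{12}-2A^b)>0$.
\end{proof}

\begin{prop}\label{count}
Let $p$ have finite order $m$. Let $X_i\subset\cS^i$ be nonempty sets of bounded
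cardinality that converge to $p$. Then $\sum_{q\in X_i}\mu(q)\le m-1$ for large
$i$.
\end{prop}

\begin{proof}
We pass to subsequences freely. By Remark \ref{recenter}(a), it suffices to
prove the following for every integer $m$.
\begin{quote}
Let $q_i=(y_i,z_i)\in X_i$, $R_i\to0$ and $\diam X_i=o(R_i)$. Suppose that the
blow-up at $(q_i,R_i)$ is $U$ and that $T^i$ has degree at most $m$ at
$(z_i,R_i)$. Then $\sum_{q\in X_i}\mu(q)\le m-1$ for large $i$.
\end{quote}
We use induction on the cardinality. If $X_i=\{q_i\}$, apply Lemma \ref{notone}
when $q_i$ is round. When it is cylindrical, apply Lemma \ref{blow}(a) and
Corollary \ref{order}.

Now let $\rho_i=\diam X_i>0$. Consider the power series $G$ with
\[
G_0=0,\qquad\max_{j\ge1}|G_j|=\max_{1\le j\le m}|G_j|=1 .
\]
They form a compact family. By Hurwitz's theorem there is $c\in(0,\frac14)$ such
that each $G'$ has at most $m-1$ zeros in $\BB_c$, counted with multiplicity.

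By Lemma \ref{blow}(b), the blow-up at $(q_i,\rho_i)$ is $U$. By Lemma
\ref{blow}(a), all boxes centered at $q_i$ with radii in $[\rho_i,R_i]$ are
$o(1)$-necks. Lemma \ref{monotone} therefore gives radii $R_i'$ with
$\nu c<\rho_i/R_i'\le c$ at which $T^i$ strongly has degree at most $m$. The
amplitudes tend to $0$ by \eqref{amp}, and the normalized polynomials converge
to some $G$ in the family.

The sets $(X_i-q_i)/R_i'$ converge to distinct critical points
$(0,\zeta_1),\dots,(0,\zeta_L)$ of $U$, where $L\ge2$ and $|\zeta_l|\le c$. This
divides $X_i$ into $L$ smaller clusters of diameter $o(R_i')$. Let $m_l$ be the
vanishing order of $G-G(\zeta_l)$ at $\zeta_l$. By Remark \ref{recenter}(b) and
the induction hypothesis, the $l$th cluster has total multiplicity at most
$m_l-1$. Finally, $\sum_l(m_l-1)\le m-1$ by the choice of $c$.
\end{proof}

Taking $u^i=u$ and $X_i=\{p,q_i\}$ shows that a point of finite order is
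isolated. With Theorem \ref{structure}, this recovers the result of \cite{FHW}
that $\cS$ consists of finitely many points and closed analytic curves.

\subsection{Vanishing, splitting and bumpy types}\label{sec:types}

\begin{lem}\label{extrema}
There is a neighborhood $\{|y|<r_0,\ |z|<\rho\}$ of $p$ in which the following
hold for large $i$. Every singular point of $u^i$ is the unique maximum point of
its section. Over every local extremum of $T^i$ there is a singular point.
\end{lem}

\begin{proof}
The only singular point of $u$ on the section $z=0$ is $p$. So it suffices to
rule out sequences of counterexamples converging to $p$. The first assertion is
then Lemma \ref{blow}(c). A local maximum of $T^i$ gives a local maximum of
$u^i$.

Let $z_i\to0$ be local minima of $T^i$. The right and left derivatives of $T^i$
are the largest and smallest values of $\partial_zu^i$ among the maximum points
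of the section. So there are maximum points $x_i^\pm$ over $z_i$ with
$\pm\partial_zu^i(x_i^\pm)\ge0$. If they coincide, they are singular. Otherwise
$\rho_i=|x_i^+-x_i^-|\to0$ and $|\nabla u^i(x_i^+)|\le K\rho_i$.

The blow-up $v$ at $(x_i^+,\rho_i)$ vanishes at $0$ and at a point $x^-=(y,0)$
with $|y|=1$. Moreover $\nabla v(0)$ and $-\nabla v(x^-)$ are nonnegative
multiples of $\partial_z$. If $\sup v>0$, both are nonzero by (F2). The convex
set $\{v\ge0\}$ then lies in $\{z=0\}$, which is absurd. So $v\le0$ and
$\nabla v(0)=0$. Now $v(x^-)=0$ contradicts Lemma \ref{blow}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
By (F1), the points of $\cS^i\cap\cO$ accumulate only on $\cC$.

(1) If $p$ is round, a strictly convex component of a level set surrounds it. By
(F1) and \cite{H}, $\cS^i\cap\cO$ is a single round point. Let $p$ be
cylindrical. It has finite order by Theorem \ref{structure}. Proposition
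\ref{count}, applied to subsets with at most $m(p)$ elements, gives finiteness
and the inequality.

List the points as $q_1,\dots,q_L$, with axial coordinates $z_1<\dots<z_L$. By
Lemma \ref{extrema}, $T^i$ has no local extremum on the $L+1$ complementary
intervals of $(-\rho,\rho)$. So it is strictly monotone on each, with directions
$\sigma_0,\dots,\sigma_L\in\{\pm1\}$. In particular the consecutive times
$u^i(q_l)=T^i(z_l)$ differ.

As $z\to z_l$, the maximum points of the sections converge to $q_l$. So
$\{u^i>u^i(q_l)\}$ approaches $q_l$ from the right exactly when $\sigma_l=1$,
and from the left exactly when $\sigma_{l-1}=-1$. Hence
\[
\iota(q_l)=\tfrac12(\sigma_{l-1}-\sigma_l).
\]
This proves the alternation, and the total index is
$\frac12(\sigma_0-\sigma_L)$. The same reasoning applies to $u$. Since
$T^i\to T$ uniformly, $\sigma_0$ and $\sigma_L$ are the directions of $T$ on the
two sides of $0$. So the total index is $\iota(p)$.

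(2) Cover $\cC$ by finitely many small neighborhoods as in Lemma \ref{extrema}.
Suppose $\cS^i\cap\cO$ contains a closed curve $\cC^i$. In each neighborhood it
is transverse to the sections, by Lemma \ref{blow}(a). So if it enters one of
them, it meets every section there. It then contains all the singular points in
that neighborhood, and it enters the adjacent ones. Hence
$\cS^i\cap\cO=\cC^i$.

Otherwise $\cS^i\cap\cO$ is finite. We may take $\cO$ to be a tubular
neighborhood of $\cC$. For small $\varepsilon>0$ and large $i$, the component of
$\{u^i\ge u(\cC)-\varepsilon\}$ containing $\cC$ is a compact subset of $\cO$.
Suppose its critical points all have the same value. Then they are its maximum
points, and the gradient flow of $u^i$ moves the loop $\cC$ into a small ball
around one of them. This is impossible, because $\cC$ is not contractible in
$\cO$.
\end{proof}

\subsection{Unfolding a singular component}\label{sec:unfold}

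We use a shooting argument of the kind found in \cite{AV}. The use of Jacobi
fields to steer a perturbation from the initial time follows \cite{SX}.

\begin{proof}[Proof of Theorem \ref{sharp}]
If $\mu(p)=1$, the constant sequence works. Otherwise let $p=0\in\cC$, and shift
time so that $u(p)=0$. If $\cC$ is a point, let $m=m(p)$. If it is a curve, let
$m\ge3$ be arbitrary. By \eqref{leading}, $T(z)=c_0z^m+o(|z|^m)$, where $c_0=0$
exactly in the case of a curve.

Choose $m-1<\gamma_-<\gamma<\gamma_+<m$ so that no homogeneous solution of
\eqref{linear} has degree in $[\gamma_-,\gamma_+]$. Let $V$ be the
finite-dimensional span of those of degree less than $\gamma$. In this proof
$\|\cdot\|$ is the supremum norm on $N_0$. Fix a bounded projection
$P:C(N_0)\to V$. For small $\vartheta$ and $\eta_0$ put
\[
\cD W=W(\vartheta\,\cdot),\qquad
\mathcal V=\{W\in C(N_0):\|W-PW\|\le\eta_0\|W\|\}.
\]

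\smallskip\noindent\emph{Step 1: an invariant cone.}
We can choose $\vartheta,\eta_0,\varepsilon_2$ so that the following holds. If
two solutions are $\varepsilon_2$-close to $U$ on $N_0$ and their difference $W$
lies in $\mathcal V$, then
\begin{equation}\label{cone}
\cD W\in\mathcal V,\qquad\|\cD W\|\ge\vartheta^\gamma\|W\|,\qquad
\|P\cD W-\cD PW\|\le\tfrac12\|\cD PW\| .
\end{equation}
Normalize $\|W\|=1$. By Lemma \ref{linearize}, it suffices to check the first two
conditions, with room to spare, for a solution $w=v+e$ of \eqref{linear} with
$v\in V$, $\|v\|\ge1-\eta_0$ and $|e|\le\eta_0$. By Lemma \ref{expand},
$e=v'+O(\eta_0|x|^{\gamma_+})$ with $v'\in V$ and $\|v'\|\le C\eta_0$. For all
small $\eta_0$ we therefore have
\[
\|\cD(v+v')\|\ge c\vartheta^{\gamma_-},\qquad
\|\cD w-\cD(v+v')\|\le C\eta_0\vartheta^{\gamma_+}.
\]
The first two conditions follow for a small $\vartheta$ independent of
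$\eta_0$. The third holds once $\eta_0\ll\vartheta^\gamma$.

\smallskip\noindent\emph{Step 2: a family of initial hypersurfaces.}
We claim that for small $R_0$ there is a linear map
$V\ni a\mapsto\phi_a\in C^\infty(\Sigma_0)$ with the following property. The
arrival time function $u_a$ of the normal graph of $\phi_a$ satisfies
\begin{equation}\label{family}
\|R_0^{-2}(u_a-u)(R_0\,\cdot)-a\|\le\eta_1\|a\|
\qquad\text{for }\|a\|\le a_0 .
\end{equation}
Here $\eta_1\ll\eta_0$ is prescribed and $a_0>0$ depends on $R_0$.

Let $w_a$ be the bounded solution of \eqref{linear} on
$S\times\R\times[-n^2,0)$ with initial value $\chi(z/L)a$, where $\chi$ is a
cutoff function. Separating variables, we see that
$\|w_a-a\|\le\frac12\eta_1\|a\|$ for a large fixed $L$. Transplant this initial
value to the nearly cylindrical part of
$\Sigma_*=R_0^{-1}\{u=-n^2R_0^2\}$, and extend it by zero.

The flow is smooth up to the time $-n^2R_0^2$. So its slice at that time depends
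smoothly on the initial hypersurface. The differential is the solution operator
of the Jacobi equation $\phi_t=\Delta\phi+|\mathrm{II}|^2\phi$. Its range is
dense in $C^\infty$, by duality and backward uniqueness for the adjoint equation
\cite{LM}. We can therefore choose $\phi_a$ so that, for small $a$, the function
$R_0^{-2}(u_a-u)(R_0\,\cdot)$ is within $R_0\|a\|$ of the transplanted value in
$C^3(\Sigma_*)$. By the comparison principle it is bounded by $C_L\|a\|$ inside
$\Sigma_*$.

Divide by $\|a\|$ and let $R_0\to0$ and $a\to0$, with $a/\|a\|\to a'$. By Lemma
\ref{linearize} and Schauder estimates up to the initial time, every limit is a
bounded solution of \eqref{linear} with the initial value of $w_{a'}$. So it
equals $w_{a'}$, and \eqref{family} follows.

\smallskip\noindent\emph{Step 3: shooting.}
Put $R_j=\vartheta^jR_0$ and
\[
W_j^a=R_j^{-m}(u_a-u)(R_j\,\cdot),\qquad
O_j=\{\|a\|<a_0:\ \|W_l^a\|<1\text{ for }0\le l\le j\}.
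\]
The functions $W^a_j$ depend continuously on $a$, by (F1). If $R_0$ is small and
$a\in\overline{O_j}$, Step 1 applies at the scales $R_0,\dots,R_j$. So for $l\le j$,
\begin{equation}\label{growth}
W_{l+1}^a\in\mathcal V,\qquad
\|W_{l+1}^a\|\ge\vartheta^{\gamma-m}\|W_l^a\| .
\end{equation}
By \eqref{family} and \eqref{growth}, the sets $O_j$ shrink to $\{0\}$, and the
map $a\mapsto PW_j^a$ vanishes on $\overline{O_j}$ only at $0$. Its local degree
there is $1$. This holds for $j=0$ by \eqref{family}, and it passes from $j$ to
$j+1$ by the last condition in \eqref{cone}.

For large $j$ and $a\in\partial O_j$ we have $\|W_j^a\|=1$, so
$\|PW^a_j\|\ge\frac12$. Hence, given $v_0\in V$ with $\|v_0\|<\frac12$, there are
$a_j\in O_j$ with $PW_j^{a_j}=v_0$. The corresponding initial hypersurfaces
converge smoothly to $\Sigma_0$.

By \eqref{growth}, $|W_j^{a_j}|\le\vartheta^{-l\gamma}$ on $\vartheta^{-l}N_0$
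for $l\le j$. By Lemma \ref{linearize}, a subsequence converges to an entire
solution of \eqref{linear} that is $O(1+|x|^\gamma)$. Lemma \ref{expand}, applied
on large boxes with exponent $\gamma_+$, shows that it lies in $V$. So it equals
$v_0$. Over $B_{R_j}$, the maximum points of the sections of $u$ and $u_{a_j}$
lie within $o(R_j)$ of the axis. Therefore the profiles $T^j$ of $u_{a_j}$
satisfy
\[
R_j^{-m}T^j(R_jz)\to c_0z^m+v_0(0,z)\qquad\text{uniformly on }[-1,1].
\]

Every polynomial in $z$ of degree at most $m-1$ is the restriction to the axis
of a caloric polynomial in $V$. If $c_0\ne0$, choose $v_0$ so that the limit is
$c_0\prod_{l=1}^m(z-l\tau)$ with $\tau>0$ small. Then $T^j$ has at least $m-1$
local extrema for large $j$. By Lemma \ref{extrema} and Theorem \ref{stability},
there are exactly $m-1$ singular points in $\cO$.

If $c_0=0$, choose the limit $\tau\prod_{l=1}^{m-1}(z-l/m)$. Then there are at
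least $m-2$ singular points in $\cO$. They do not lie on a singular curve, for
then $T^j$ would be constant on $B_{R_j}$. So the singular set in $\cO$ is
finite. Let $m\to\infty$ and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Assume (H1). By Theorem \ref{stability}, a curve is replaced by one curve, and a
point $p$ by at most one point. This point exists by the index identity if
$\iota(p)\ne0$, and by (H3) otherwise. It has the index, and hence the type, of
$p$.

If $\mu(p)=1$, then $p$ is round or its normalized profiles accumulate only at
$\pm z^2$. So $\iota(p)\ne0$, and Theorem \ref{stability}(1) gives exactly one
nearby singular point, of the same type. By Theorem \ref{sharp}, every other
component at the first singular time can be broken into at least two
components.
\end{proof}

\begin{thebibliography}{SWX}

\bibitem[AAG]{AAG} S. Altschuler, S. Angenent, Y. Giga, \emph{Mean curvature
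flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995).

\bibitem[An]{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy.
Soc. Edinburgh Sect. A 115 (1990).

\bibitem[AV]{AV} S. Angenent, J. J. L. Vel\'azquez, \emph{Degenerate
neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).

\bibitem[BL]{BL} R. Bamler, Y. Lai, \emph{The PDE-ODI principle and cylindrical
mean curvature flows}, arXiv:2512.25050.

\bibitem[BC]{BC} S. Brendle, K. Choi, \emph{Uniqueness of convex ancient
solutions to mean curvature flow in $\R^3$}, Invent. Math. 217 (2019); and
\emph{in higher dimensions}, Geom. Topol. 25 (2021).

\bibitem[CHN]{CHN} J. Cheeger, R. Haslhofer, A. Naber, \emph{Quantitative
stratification and the regularity of mean curvature flow}, Geom. Funct. Anal.
23 (2013).

\bibitem[CDS]{CDS} K. Choi, P. Daskalopoulos, N. Sesum, \emph{Formation and
structural stability of nondegenerate neckpinches}, arXiv:2609.08112.

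\bibitem[CM1]{CM1} T. H. Colding, W. P. Minicozzi II, \emph{Uniqueness of
blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[CM2]{CM2} \bysame, \emph{The singular set of mean curvature flow with
generic singularities}, Invent. Math. 204 (2016).

\bibitem[CM3]{CM3} \bysame, \emph{Differentiability of the arrival time}, Comm.
Pure Appl. Math. 69 (2016).

\bibitem[CM4]{CM4} \bysame, \emph{Regularity of the level set flow}, Comm. Pure
Appl. Math. 71 (2018).

\bibitem[CM5]{CM5} \bysame, \emph{Quantitative uniqueness for mean curvature
flow}, arXiv:2502.03634.

\bibitem[DHS]{DHS} J. M. Daniels-Holgate, O. Hershkovits, G. Sz\'ekelyhidi,
\emph{Generic mean curvature flow has finitely many singularities},
arXiv:2610.12763.

\bibitem[EH]{EH} K. Ecker, G. Huisken, \emph{Interior estimates for
hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).

\bibitem[EPS]{EPS} J. Escher, J. Pr\"uss, G. Simonett, \emph{A new approach to
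the regularity of solutions for parabolic equations}, in Evolution Equations,
Dekker, 2003.

\bibitem[ES]{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean
curvature I}, J. Differential Geom. 33 (1991).

\bibitem[FHW]{FHW} H. Fang, Y. Han, Z. Wang, \emph{Structure of singular sets
for mean convex mean curvature flows}, arXiv:2612.28123.

\bibitem[G]{G} S.-H. Guo, \emph{Stability and singular set of the two-convex
level set flow}, arXiv preprint, December 2024.

\bibitem[HK]{HK} R. Haslhofer, B. Kleiner, \emph{Mean curvature flow of mean
convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[H]{H} G. Huisken, \emph{Flow by mean curvature of convex surfaces into
spheres}, J. Differential Geom. 20 (1984).

\bibitem[LM]{LM} J.-L. Lions, B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde
dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960).

\bibitem[SS]{SS} F. Schulze, N. Sesum, \emph{Stability of neckpinch
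singularities}, arXiv preprint, 2020.

\bibitem[Si]{Si} L. Simon, \emph{Theorems on regularity and singularity of
energy minimizing maps}, Birkh\"auser, 1996.

\bibitem[SWX]{SWX} A. Sun, Z. Wang, J. Xue, \emph{Regularity of cylindrical
singular sets of mean curvature flow}, arXiv:2509.01707.

\bibitem[SX]{SX} A. Sun, J. Xue, \emph{Mean curvature flows with cylindrical
singularities II: stability and genericity}, arXiv:2609.19390.

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the
mean curvature flow}, arXiv:2603.11022.

\bibitem[W1]{W1} B. White, \emph{The size of the singular set in mean curvature
flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem[W2]{W2} \bysame, \emph{The nature of singularities in mean curvature
flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003); and \emph{Subsequent
singularities in mean-convex mean curvature flow}, Calc. Var. Partial
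Differential Equations 54 (2015).

\end{thebibliography}
\end{document}
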